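\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,booktabs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Nm}{N}

\title{Quadratic points on modular curves $X_0(N)$ for a density one set of levels}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Modular curves, quadratic points, isogenies, $\Q$-curves}

\begin{document}

\begin{abstract}
We determine the quadratic points on $X_0(N)$ for an explicit set of levels $N$ of density one. If $N=pm$ with
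$$m\notin\{1,2,3,5,7,11,13,17,37\}$$
and $p$ is an admissible prime, then every quadratic point is a cusp or a CM point. The admissible primes include all $23\le p<389$ other than $37,43,67,73$, and all $p\equiv2\pmod 3$ from $23$ on. We also reduce all prime levels $131<p<389$ to $X_0^+(p)(\Q)$, which settles $23$ of them. The method is to go down to $X_0(p)$ without a prior list of its quadratic points.
\end{abstract}

\maketitle

\section{Introduction}

The degrees of cyclic isogenies of elliptic curves over $\Q$ were classified by Mazur \cite{Ma78} and Kenku \cite{Ke}. No such classification is known for the family of all quadratic fields. Elliptic curves with complex multiplication (CM) give quadratic points on $X_0(N)$ for infinitely many $N$, and these points are well understood \cite{CS}. The problem is to find the others. We call a point \emph{non-CM} if it is neither a cusp nor a CM point.

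\begin{conjecture}[\cite{AKMNOV}]\label{conj}
For $N$ large enough, $X_0(N)$ has no non-CM quadratic points.
\end{conjecture}

Quadratic points have so far been determined one level at a time, by Bruin and Najman \cite{BN}, \"Ozman and Siksek \cite{OS}, Box \cite{Box}, Najman and Vukorepa \cite{NV}, Banwait, Najman and Padurariu \cite{BNP}, and Ad\v zaga, Keller, Michaud-Jacobs, Najman, \"Ozman and Vukorepa \cite{AKMNOV}, among others. Najman and Novak \cite{NN} completed the range $N\le100$ by ``going down'' to a divisor of $N$ at which the quadratic points were already known. A few larger levels are also known, including the primes up to $131$.

In a different direction, \c Turca\c s \cite{Tu} deduces Conjecture \ref{conj} from the Bombieri--Lang conjecture. He also reports an announcement by Alp\"oge, without proofs, of that conjecture and of a bound exceeding $2^{2^{2^{20}}}$ for prime isogeny degrees. Such bounds say nothing about a given level of moderate size.

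Our aim is an exact answer for almost all levels. Let $J_0^-(p)=J_0(p)/(1+w_p)J_0(p)$.

\begin{definition}
A prime $p\ge23$ with $p\notin\{37,43,67,73\}$ is \emph{admissible} if at least one of the following holds.
\begin{itemize}
\item[(A)] The group $J_0^-(p)(\Q)$ is finite.
\item[(B)] The thirteen rational CM $j$-invariants have at least three distinct supersingular reductions modulo $p$.
\end{itemize}
\end{definition}

Condition (A) holds for all $p<389$ \cite{Br,KL}. Condition (B) holds for all $p\equiv2\pmod3$ with $p\geq 23$, as one sees from $j=0$, $54000$ and $-12288000$. For large $p$ it depends only on the splitting of $p$ in the nine imaginary quadratic fields of class number one, and it holds for a set of primes of density $61/64$. Put
$$\EE=\{2,3,5,7,11,13,17,37\}.$$
These are the prime degrees of isogenies of non-CM elliptic curves over $\Q$.

\begin{theorem}\label{main}
Let $p$ be an admissible prime and let $N=pm$.
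\begin{itemize}
\item[(a)] If $m\notin\{1\}\cup\EE$, then every quadratic point on $X_0(N)$ is a cusp or a CM point.
\item[(b)] If $m\in\EE$, then every non-CM quadratic point on $X_0(N)$ maps to a rational point of $X_0(N)/w_p$ or of $X_0(N)/w_m$.
\end{itemize}
\end{theorem}

There is no size condition, and $m$ may be divisible by $p$. For instance, (a) applies to $N=212$, $230$, $437$, $529$ and $667$. The sum of the reciprocals of the admissible primes diverges, so the levels covered by (a) have density one.

\begin{theorem}\label{prime}
Let $131<p<389$ be a prime. Every non-CM quadratic point on $X_0(p)$ maps to a rational point of $X_0^+(p)$.
\end{theorem}

\begin{corollary}\label{list}
Let $p$ be a prime with $137\le p\le227$ and $p\ne193$, or one of $239$, $251$, $263$, $269$, $271$, $311$, $359$. Then $X_0(p)$ has exactly one conjugate pair of non-CM quadratic points if $p\in\{137,191,311\}$, and none otherwise.
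\end{corollary}

Going down produces rational points on Atkin--Lehner quotients. In \cite{NN} these are found by computing with each quotient. We use instead the following analogue of Mazur's theorem for quadratic $\Q$-curves.

\begin{theorem}\label{qcurve}
Let $d\ge23$ be a prime and let $m>1$ be prime to $d$. If $X_0(dm)/w_d$ has a non-CM rational point, then $m\in\EE$. The same holds for $d=19$ if $m$ is prime.
\end{theorem}

We do not prove Conjecture \ref{conj}. Left open in general are the levels with no admissible prime factor, and the levels $pm$ with $m\in\{1\}\cup\EE$. The case $m=1$ contains the problem of determining $X_0^+(p)(\Q)$.

Several of the ideas we use are due to others. Comparing degeneracy maps in the toric part of $J_0(p)$ goes back to Momose \cite{Mo}. The use of supersingular reductions of CM curves there is due to Parent \cite{Pa} and Rebolledo \cite{Re}, and recently reappeared in \cite{Yap}. Our treatment of isogeny characters follows Mazur \cite{Ma78}. Integrality for $\Q$-curves was studied by Ellenberg \cite{El} and Le Fourn \cite{LF}. Le Fourn combined it with Runge's method, as in \cite{BP}, to get a very large bound for isogeny primes of $\Q$-curves over imaginary quadratic fields. We obtain exact results by replacing height bounds with injectivity statements, $p$-adic and real. We use published tables but no new machine computation.

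Section \ref{sec:not} fixes notation. Section \ref{sec:down} develops the going-down step, and Section \ref{sec:q} proves Theorem \ref{qcurve}. The remaining results are deduced in Section \ref{sec:res}. The tables are in Section \ref{sec:tab}.

\section{Conventions and notation}\label{sec:not}

Throughout, $K$ is a quadratic field and $\sigma$ is its nontrivial automorphism. Isomorphisms and isogenies are over $\overline\Q$ unless stated otherwise. Two isogenous non-CM curves are joined by a cyclic isogeny, which is unique up to sign. In particular, a curve with a cyclic endomorphism of degree $>1$ has CM. If $N\neq 37$ has a prime factor $\ge19$, then $X_0(N)$ has no non-CM rational points \cite{Ma78,Ke}.

For a prime $p$ we write $w=w_p$, and we put $e=12/\gcd(12,p-1)$, $n=e(p-1)/12$ and
$$h=h_p=\bigl(\eta(\tau)/\eta(p\tau)\bigr)^{2e}.$$
This is a function on $X_0(p)$ over $\Q$ with divisor $n(0)-n(\infty)$. It satisfies $h\circ w=p^e/h$, and both $h$ and $p^e/h$ are integral over $\Z[j]$. It is a Hauptmodul for $p\in\{2,3,5,7,13\}$. For all other $p$ we have $n\ge3$.

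\subsection{Positions}
For the rest of this section let $p\ge11$ and $p\ne13$. Fix $\overline\Q\subset\overline\Q_p$ and normalize $v(p)=1$. The Deligne--Rapoport model \cite{DR} of $X_0(p)$ reduces to two $j$-lines $Z_\infty\ni\infty$ and $Z_0\ni0$, which cross at the set $S$ of supersingular invariants. The node $s$ has thickness $k_s=3$ if $s=0$, $k_s=2$ if $s=1728$, and $k_s=1$ otherwise. The points reducing to $s$ form an annulus $A_s$.

Let $s\in S\cap\F_p$. Then $w$ preserves $A_s$. The completed local ring at $s$ is $\Z_p[[z,z']]/(zz'-\pi)$, where $v(\pi)=k_s$ and $z$ is a parameter on $Z_\infty$. In this ring $h$ is $z^{e/k_s}$ times a unit. The exponent is prime to $p$, so we can choose the coordinates with
\begin{equation}\label{eq:h}
h=cz^{e/k_s},\quad c\in\Z_p^\times,\qquad z\circ w=z'=\pi/z .
\end{equation}

The \emph{position} of $P=(E,C)\in A_s$ is $x(P)=v(z(P))/k_s$. If $P$ reduces to a smooth point of $Z_\infty$ or $Z_0$, we put $x(P)=0$ or $1$, respectively. Then $x(wP)=1-x(P)$, and $v(h(P))=e\,x(P)$ when $j(E)$ is integral. The number $1-x(P)$ is the valuation of the action of $E\to E/C$ on the invariant differentials of semistable models. Hence position is invariant under isogenies of degree prime to $p$.

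\begin{lemma}\label{pos}
Let $P\in X_0(p)(K)$ be a non-CM point, and let $\epsilon$ be the ramification index of $p$ in $K$.
\begin{itemize}
\item[(a)] If $P\in A_s$, then $s\in\F_p$ and $x(P)\in\frac1{\epsilon k_s}\Z$. If $p$ does not split, then $P$ and $P^\sigma$ have the same position, and lie in the same annulus when supersingular.
\item[(b)] The two steps of a $K$-rational cyclic $p^2$-isogeny of non-CM curves have the same position, which is $0$ or $1$.
\end{itemize}
\end{lemma}

\begin{proof}
If $s\notin\F_p$, then $k_s=1$. A point of $A_s$ then needs both a ramified extension and a residue extension, so it has degree at least $4$. The rest of (a) is clear.

For (b), the middle curve has two $K$-rational subgroups of order $p$. If it is supersingular, at most one subgroup of order $p$ has position less than $p/(p+1)$ \cite[\S3]{Ka}, whereas (a) gives positions at most $5/6$. So it is not supersingular, and at most one of the two subgroups has position $0$. If both had position $1$, the twelfth power of the mod $p$ cyclotomic character would be trivial on inertia, forcing $p-1\mid24$. So the positions are $0$ and $1$, and (b) follows on reversing one step.
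\end{proof}

By (a), the annulus containing $P$ is determined by $x(P)$, unless $p$ ramifies and $x(P)=1/2$. We call $P$ \emph{balanced} if $x(P)+x(P^\sigma)=1$.

\subsection{Uniformization}
The Jacobian $J=J_0(p)$ is $p$-adically the quotient of a torus $T$ by a lattice \cite{MD}. The character group of $T$ is the group $\Lambda=\Z[S]^0$ of divisors of degree zero on $S$. Frobenius acts on $\Lambda$ by $s\mapsto s^p$, and $w$ acts as minus Frobenius. The identity component $J^0$ of the N\'eron model corresponds to the maximal bounded subgroup of $T$. So each $\gamma\in\Lambda$ defines a character $\chi_\gamma$ on the integral points of $J^0$.

Let $U_0$ be the locus $x=0$, and let $U$ be the union of $U_0$ and all the annuli. On $U$ the map $y\mapsto[y-\infty]$ lifts to an analytic map $\iota:U\to T$ with $\iota(\infty)=1$. Put $f_\gamma=\gamma\circ\iota$. On $U_0$ this is a unit with reduction
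$$F_\gamma(j)=\prod_{s\in S}(j-s)^{\gamma_s}.$$
On $A_s$ it is $z^{\gamma_s}$ times a unit of the local ring, so
\begin{equation}\label{eq:val}
v(f_\gamma(y))=\gamma_sk_s\,x(y)\qquad(y\in A_s).
\end{equation}
If $\gamma$ is supported on $S\cap\F_p$, then $w\gamma=-\gamma$, and $d\log f_\gamma$ extends to a holomorphic differential which $w$ negates. Finally, put
$$M=J(\Q)\cap J^0(\Z_p).$$

\begin{lemma}\label{bal}
Let $P$ be a balanced non-CM quadratic point with $x(P)\le1/2$, and put $y=wP^\sigma$. Then $P$ and $y$ have the same position, and lie in the same annulus when supersingular. The class $D=[P+P^\sigma-\infty-0]$ lies in $M$, and $\chi_\gamma(D)=f_\gamma(P)/f_\gamma(y)$ whenever $w\gamma=-\gamma$.
\end{lemma}

\begin{proof}
The first claim follows from Lemma \ref{pos}(a). Since $D=[P-y]+(1+w)[y-\infty]$, it lifts to $\iota(P)\iota(y)^{-1}\cdot(1+w)\iota(y)$. For $s\in\F_p$ we have $(\gamma+w\gamma)_s=0$ for all $\gamma\in\Lambda$. So every character takes a unit value on this lift, by \eqref{eq:val}. The formula follows.
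\end{proof}

\section{Going down at a prime}\label{sec:down}

We keep the assumptions $p\ge11$ and $p\ne13$. Let $\TT$ be the Hecke algebra. By Mazur \cite{Ma77}, the torsion subgroup of $J(\Q)$ is generated by $[0-\infty]$, has order $n$, and injects into the component group at $p$. Thus $M$ is torsion-free. He also shows that this subgroup maps isomorphically onto $\tilde J(\Q)$, where $\tilde J$ is the Eisenstein quotient.

Let $B\subset J$ be the sum of the simple abelian subvarieties with infinitely many rational points. The next lemma is close to results of Emerton \cite{Em}. We include a proof.

\begin{lemma}\label{kill}
The image of $M$ in $\tilde J(\Q)$ is zero. If $\gamma\in\Lambda$ is Frobenius-invariant and trivial on the torus of $B$, then $\chi_\gamma$ is trivial on $M$.
\end{lemma}

\begin{proof}
Let $\fm\subset\TT$ be an Eisenstein maximal ideal. Since $\tilde J(\Q)$ is finite, so is $M_\fm$. As $M$ is torsion-free, $M_\fm=0$. This proves the first claim.

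Let $M_1=M\cap B^0(\Z_p)$, and let $M_2\supset M_1$ be the common kernel of the $\chi_\gamma$ in the statement. The $\TT$-module $M/M_1$ is finite, and it is an extension of a submodule of $(J/B)(\Q)$ by a submodule of the component group $\Phi_B$. The characters take values in $\Z_p^\times$, so $p-1$ kills $M/M_2$. It therefore suffices to show that $(J/B)(\Q)$ and $\Phi_B$ vanish at every non-Eisenstein $\fm$ of residue characteristic $\ell\ne p$.

The representation $\bar\rho_\fm$ is irreducible \cite[II.14]{Ma77}. It is ramified at $p$, by \cite{Ri} for odd $\ell$ and by \cite{Ta} for $\ell=2$. Inertia at $p$ acts unipotently, so $\bar\rho_\fm$ is absolutely irreducible. By \cite{Ca}, it lifts to $\rho:G_\Q\to\mathrm{GL}_2(\TT_\fm)$, and $\TT_\fm[G_\Q]$ acts on the $\fm$-adic Tate module of $J$ through $M_2(\TT_\fm)$. Hence $(J/B)[\fm]$ has no nonzero Galois invariants, and the $\fm$-adic Tate module of $B$ has the form $\rho\otimes V$ with $V$ torsion-free.

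For a generator $g$ of tame inertia at $p$, the matrix $\rho(g)-1$ has square zero and is nonzero modulo $\fm$. It is thus conjugate to $\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$, and the cokernel of $g-1$ on $\rho\otimes V$ is torsion-free. By Grothendieck's description of component groups, the torsion of this cokernel is $(\Phi_B)_\fm$.
\end{proof}

Call $\Sigma\subset S\cap\F_p$ \emph{good} if it contains $S\cap\{0,1728\}$, and $\chi_\gamma$ is trivial on $M$ for all $\gamma\in\Z[\Sigma]^0$.

\begin{lemma}\label{good}
The set of supersingular reductions of the rational CM $j$-invariants is good. Under \textup{(A)}, the set $S\cap\F_p$ is good. Every admissible prime other than $97,163,193$ has a good set with at least three elements.
\end{lemma}

\begin{proof}
Let $s$ be the reduction of a CM invariant of a maximal order of class number one in which $p$ is inert. By Gross's formula \cite{Gr}, in the form used in \cite[\S4]{Pa}, the component of $[s]\in\Q[S]$ at a newform $f$ vanishes if $L(f,1)=0$. The four non-maximal orders are obtained from the maximal ones by applying $T_2$ or $T_3$, so the same holds for them. If $L(f,1)\ne0$, then $f$ does not occur in $B$ \cite{KL}. Now apply Lemma \ref{kill}.

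Under (A), $w$ acts trivially on $B$. So every $\gamma$ with $w\gamma=-\gamma$ is trivial on the torus of $B$, and Lemma \ref{kill} applies again. In terms of class numbers,
\begin{equation}\label{eq:count}
\#(S\cap\F_p)=\tfrac12\mathrm h(-4p),\quad \mathrm h(-p),\quad 2\mathrm h(-p)
\end{equation}
for $p\equiv1\pmod4$, $p\equiv7\pmod8$ and $p\equiv3\pmod8$, respectively. By the lists of fields of small class number \cite{Wa}, this is less than $3$ only for $p\le19$ and $p\in\{37,43,67,73,97,163,193\}$.
\end{proof}

A \emph{region} is either $U_0$, or a circle consisting of the points of one annulus $A_s$, $s\in\F_p$, with a fixed position $\le1/2$.

\begin{lemma}\label{sep}
Let $\Sigma\subset S\cap\F_p$ have at least three elements, and let $\gamma$ range over $\Z[\Sigma]^0$.
\begin{itemize}
\item[(a)] Let $R_1,R_2$ be regions such that any circle among them lies in some $A_s$ with $s\in\Sigma$. If both lie in the same annulus, assume that $R_1=R_2$ and that its position is less than $1/2$. If $y_i,y_i'\in R_i$ and
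$$f_\gamma(y_1)f_\gamma(y_2)=f_\gamma(y_1')f_\gamma(y_2')\quad\text{for all }\gamma,$$
then $y_1+y_2=y_1'+y_2'$ as divisors.
\item[(b)] Let $y,y'\in A_s$ have position $1/2$, where $s\in\F_p\setminus\Sigma$. If $f_\gamma(y)=f_\gamma(y')$ for all $\gamma$, then $y=y'$ or both are fixed by $w$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Extend scalars. On a circle we use the coordinate $Z=z/\varpi$, where $|\varpi|=|z|$. Every region is then the generic fibre of a smooth formal scheme. A tuple of functions on such a scheme is injective on integral points if its reduction is an immersion. We apply this to $R_1\times R_2$, or to the symmetric square when $R_1=R_2$. After scaling by a constant, $f_\gamma$ reduces to $Z^{\gamma_s}$ on a circle in $A_s$.

If $R_1=R_2=U_0$, a point of the reduced symmetric square is a binary quadratic form $G$, up to scaling. The reduced functions are $\prod_sG(s,1)^{\gamma_s}$. They give an immersion, because three values of $G$ are linear coordinates on the space of forms.

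If $R_1\subset A_s$ and $R_2=U_0$, the reduced functions are $Z^{\gamma_s}F_\gamma(j)$. Taking $\gamma=[s']-[s'']$ with $s',s''\ne s$ recovers $j$, and taking $\gamma_s=1$ then recovers $Z$.

If $R_1\subset A_s$ and $R_2\subset A_{s'}$ with $s\ne s'$, the reduced functions are $Z_1^{\gamma_s}Z_2^{\gamma_{s'}}$. These include $Z_1$ and $Z_2$.

Finally, let $R_1=R_2\subset A_s$. Taking $\gamma_s=1$ gives $Z_1Z_2$. For $\gamma=[s']-[s'']$ with $s',s''\ne s$, we have $f_\gamma=c(1+bz+\cdots)$. Here $b$ is a unit, because $F_\gamma$ has degree one, and the omitted terms lie in the ideal $(z^2,z')$. Since $|z'|<|z|$, the function $\varpi^{-1}\bigl(c^{-2}f_\gamma(y_1)f_\gamma(y_2)-1\bigr)$ reduces to $b(Z_1+Z_2)$. This again gives an immersion.

(b) As $\gamma_s=0$ and $w$ negates $d\log f_\gamma$, we have on $A_s$
$$d\log f_\gamma=\sum_{i\ge1}b_i(z^i+z'^i)\frac{dz}z,\qquad b_i\in\Z_p.$$
The function $H_\gamma=\sum_i b_i(z^i-z'^i)/i$ takes the same value at $y$ and $y'$, and so does every $\Z_p$-linear combination of the $H_\gamma$. The differentials $d\log F_\gamma$ span the differentials on the $j$-line with simple poles along $\Sigma$. This is a very ample system, of degree $\#\Sigma-2$. Hence there are combinations $H_1$ and $H_2$ with $(b_1,b_2)=(1,0)$ and $(0,2)$.

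Put $W=(z+z')/\varpi$. We have $v(\varpi)\ge1/2$, so $v(\varpi^{i-2}/i)>0$ for $i\ge3$. Therefore
$$H_1=(z-z')g_1(W),\qquad H_2=\varpi(z-z')g_2(W),$$
where $g_1,g_2$ are integral convergent power series reducing to $1$ and $W$. If $H_1(y)=0$, then $z=z'$ at both points, so both are fixed by $w$. Otherwise $g_2/g_1$, which is injective on the unit disc, takes the same value at both points. Then $W$ and $z-z'$ agree at $y$ and $y'$, so $y=y'$.
\end{proof}

\begin{proposition}\label{local}
Suppose that $p\ge23$ has a good set with at least three elements. Let $P\in X_0(p)(K)$ be a non-CM quadratic point.
\begin{itemize}
\item[(a)] If $P$ is balanced, then $P^\sigma=wP$.
\item[(b)] Suppose that $P$ is not balanced. If $P'\in X_0(p)(K)$ is non-CM, with $x(P')=x(P)$ and $x(P'^\sigma)=x(P^\sigma)$, then $P'\in\{P,P^\sigma\}$.
\item[(c)] The positions of $P$ and $P^\sigma$ are not both $0$.
\end{itemize}
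\end{proposition}

\begin{proof}
Let $\Sigma$ be the good set and let $\gamma\in\Z[\Sigma]^0$.

(a) We may assume $x(P)\le1/2$. Lemma \ref{bal} gives $f_\gamma(P)=f_\gamma(wP^\sigma)$. If $P$ lies in $U_0$, or in $A_s$ with $s\in\Sigma$, apply Lemma \ref{sep}(a) with $y_2=y_2'=\infty$. Otherwise $k_s=1$, so $x(P)=1/2$ and Lemma \ref{sep}(b) applies. Fixed points of $w$ have CM, so $P=wP^\sigma$.

(b) By Lemma \ref{pos}(a), the only annuli that can occur are $A_0$ and $A_{1728}$. Moreover $P'$ lies in the same annulus as $P$ when these are supersingular, and likewise for the conjugates. So $[P-P']+[P^\sigma-P'^\sigma]\in M$, and $\chi_\gamma$ is trivial on this class.

If one of the pairs $(P,P')$, $(P^\sigma,P'^\sigma)$ has position greater than $1/2$, apply $w$ to it and swap its members. This does not change the value of $\chi_\gamma$, as $w\gamma=-\gamma$. The resulting pairs satisfy the hypotheses of Lemma \ref{sep}(a), because $P$ is not balanced. If neither pair or both pairs were changed, we get $P+P^\sigma=P'+P'^\sigma$. If exactly one was changed, we get $P=P'$ or $P=wP^\sigma$, and the latter would make $P$ balanced.

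(c) Otherwise $[P+P^\sigma-2\infty]\in M$, and Lemma \ref{sep}(a) gives $P=\infty$.
\end{proof}

\begin{corollary}\label{down}
Let $p\ge23$, $p\neq 37$. Suppose that $p$ has a good set with at least three elements, or that $Q^\sigma=wQ$ for every non-CM quadratic point $Q$ on $X_0(p)$. Let $P$ be a non-CM quadratic point on $X_0(pm)$, with $m>1$. Then $p\nmid m$, and either $P^\sigma=w_pP$, or $m$ is prime and $P^\sigma=w_mP$.
\end{corollary}

\begin{proof}
Under the second hypothesis every non-CM quadratic point of $X_0(p)$ is balanced. So Proposition \ref{local}(a) and (b) hold under either hypothesis.

Suppose $p\mid m$. Let $E_0\to E_1\to E_2$ be a cyclic $p^2$-isogeny over $K$, with steps $Q,Q'\in X_0(p)(K)$. By Lemma \ref{pos}(b), $Q$ and $Q'$ have the same position, and so do their conjugates. Hence either $Q^\sigma=wQ$ and $Q'^\sigma=wQ'$, or $Q'\in\{Q,Q^\sigma\}$. If $Q'=Q$, then $E_0\cong E_1$. In the other cases $E_1\cong E_0^\sigma$ and $E_2\cong E_1^\sigma\cong E_0$. Each case gives CM, so $p\nmid m$.

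Write $P=(E,C_p,C_m)$. For $k\mid m$, let $Q_k\in X_0(p)(K)$ be the image of $(E,C_p)$ under $E\to E/C_k$. These points are distinct and have the same position, as do their conjugates.

If they are balanced, then $E^\sigma\cong E/C_p$ and $(E/C_m)^\sigma\cong E/(C_p+C_m)$. By uniqueness of cyclic isogenies, $P^\sigma=w_pP$. If they are not balanced, then all $Q_k$ lie in $\{Q_1,Q_1^\sigma\}$. So $m$ is prime and $Q_m=Q_1^\sigma$, which gives $P^\sigma=w_mP$.
\end{proof}

\section{Isogenies of quadratic $\Q$-curves}\label{sec:q}

Let $d\ge19$ be a prime and let $m>1$ be prime to $d$. Suppose that $X_0(dm)/w_d$ has a non-CM rational point. It lifts to a quadratic point. So there are a non-CM curve $E/K$, a $G_K$-stable cyclic subgroup $C_m$, and an isogeny $\mu:E^\sigma\to E$ of degree $d$ with $\mu(C_m^\sigma)=C_m$.

Let $q$ be a prime dividing $m$. A \emph{$q$-step} is a $q$-isogeny, or the dual of one, between two of the curves $E/C_k$ with $k\mid m$. It gives a point $P\in X_0(q)(K)$ whose conjugate is its image under a $d$-isogeny. Since there is no CM,
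\begin{equation}\label{eq:ne}
P^\sigma\ne P,\qquad P^\sigma\ne w_qP,\qquad P\ne w_qP.
\end{equation}
We now use the notation of Section \ref{sec:not} for the prime $q$. For $q\geq 11$, $q\ne13$, the points $P$ and $P^\sigma$ have a common position $x$.

If $j(E)$ is integral, then $h(P)$ and $h(P^\sigma)$ generate the same ideal of $\OO_K$. Indeed, they are units away from $q$. A power of their ratio is also a ratio of values of $h_d$, by the identity $h_q(\tau)^{12/e_q}/h_q(d\tau)^{12/e_q}=h_d(\tau)^{12/e_d}/h_d(q\tau)^{12/e_d}$, and so the ratio is a unit at $q$.

\subsection{Integrality}

\begin{lemma}\label{int}
\leavevmode
\begin{itemize}
\item[(a)] If $(d,q)\ne(23,2)$, then $j(E)$ is integral away from $2$.
\item[(b)] If $m$ is composite, then $j(E)$ is integral, except possibly when $d=23$ and $m$ is a power of $2$.
\item[(c)] If $q\ge11$, $q\ne13$ and $x=1/2$, then $j(E)$ is integral.
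\end{itemize}
\end{lemma}

\begin{proof}
Suppose that $j(E)$ is not integral at a place above $\ell$. The Tate parameters of $E$ and $E^\sigma$ at this place have valuations in the ratio $d^{\pm1}$. So $\ell$ splits in $K$, and the parameters lie in $\Q_\ell$.

(a) By Ogg's list of hyperelliptic levels \cite{Og}, the curve $Y=X_0(dq)/w_d$ has positive genus. Its cusps $0$ and $\infty$ are distinct, so some holomorphic differential on $Y$ has nonzero integral from $0$ to $i\infty$. The differentials on $Y$ are spanned by
\begin{itemize}
\item the $w_d$-invariant newforms of level $dq$;
\item the forms $f(\tau)+df(d\tau)$, with $f$ a newform of level $q$;
\item forms coming from $w_d$-invariant newforms of level $d$, whose integrals vanish.
\end{itemize}
So there is a differential $\sum a_i\xi^i\,d\xi/\xi$ on $Y$, with $\xi=e^{2\pi i\tau}$, $a_1=1$ and all $a_i$ algebraic integers, which belongs to a newform with $L(f,1)\ne0$. By \cite{KL}, its $\ell$-adic integral from $\infty$ to any rational point of $Y$ vanishes.

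Take a $q$-step. Among its two curves and their conjugates, let $\xi$ be the Tate parameter of least valuation. Then $(\mathrm{Tate}(\xi),\mu_{dq})$ gives a rational point of $Y$, so
\begin{equation}\label{eq:log}
\sum_{i\ge1}a_i\xi^i/i=0.
\end{equation}
The first term dominates unless $\ell=2$ and $v_2(\xi)=1$. This proves (a).

(b) Choose primes $q,q'$ with $qq'\mid m$ and $(d,q)\ne(23,2)$. Then $\ell=2$, and every $q$-step has least valuation $1$. If $q'\ne q$, two $q$-steps related by a $q'$-isogeny have least valuations in the ratio $q'$, which is a contradiction.

If $q'=q$, take two consecutive $q$-steps. Only the quotient by $\mu_q$ increases the valuation. So the two end curves, or their conjugates, have as parameters two distinct $q$-th roots of the parameter of the middle curve. Both lie in $\Q_2$, so $q=2$ and \eqref{eq:log} holds for $\xi$ and $-\xi$. Subtracting gives $\sum_{i\text{ odd}}a_i\xi^i/i=0$, in which the first term dominates.

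(c) Here $\ell\ne q$. The point $P$ is balanced, so $[P+P^\sigma-\infty-0]$ vanishes in $\tilde J(\Q)$ by Lemmas \ref{bal} and \ref{kill}. The points $P$ and $P^\sigma$ reduce to the same cusp modulo $\ell$. Hence $[0-\infty]$ reduces to zero in $\tilde J(\F_\ell)$. It has order $n\ge3$, but a torsion point in the kernel of reduction over $\Q_\ell$ has order at most $2$.
\end{proof}

\subsection{The isogeny character}

\begin{lemma}\label{char}
Let $q\ge11$ and $q\ne13$. Then $x\in\{0,\frac13,\frac12,\frac23,1\}$. If $x\in\{0,1\}$, then $q=37$. If $x\in\{\frac13,\frac23\}$, then $q\in\{11,17\}$.
\end{lemma}

\begin{proof}
We may take $P=(E,C_q)$. For $g\in G_\Q$, let $R(g)$ be the action of $g$ on the torsion of $E$ if $g\in G_K$, and this action followed by $\mu$ otherwise. Then $R$ is a projective representation, and $R(g)^2=\pm dR(g^2)$ for $g\notin G_K$. It preserves $C_q$. The ratio of the eigenvalues on $C_q$ and $E[q]/C_q$ is a character $\theta:G_\Q\to\F_q^\times$.

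Let $\ell$ be a prime of potentially good reduction, and let $g$ be an inertia or Frobenius element at $\ell$. On the prime-to-$\ell$ torsion, $R(g)$ is induced by an endomorphism $\alpha_g$ of the reduced curve. Its degree is $1$ or $d$ in the first case, and $\ell$ or $d\ell$ in the second. If $g\notin G_K$, then $d$ divides $\alpha_g^2$, and hence $d\mid\tr\alpha_g$. For $g$ in inertia, $\alpha_g$ is therefore an automorphism or has trace zero, so its order modulo scalars is at most $3$. Thus $\theta^6$ is unramified at such primes $\ell\ne q$. The primes of potentially multiplicative reduction split in $K$, and $\theta$ is unramified at those different from $q$.

Let $\kappa_q$ be the mod $q$ cyclotomic character. We claim that
\begin{equation}\label{eq:theta}
\theta^6=\kappa_q^{6(1-2x)}.
\end{equation}
It suffices to check this on inertia at $q$. In the potentially multiplicative case it follows from the Tate curve. Otherwise $g\mapsto\alpha_g$, taken modulo scalars, has finite image of order prime to $q$. The image is therefore cyclic, of order $k\le3$. The kernel is the inertia group of a tame extension of degree $k$, over which a quadratic twist of $E$ has good reduction. In particular $r=k(1-x)$ is an integer. By the Oort--Tate classification, as in \cite[\S5]{Ma78}, this kernel acts on $C_q$ by $\psi^r$ up to sign, where $\psi$ is the fundamental character with $\psi^k=\kappa_q$. Hence $\theta^k=\kappa_q^{2r-k}$ on the full inertia group. This proves \eqref{eq:theta} and the first assertion.

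By Lemma \ref{int}(a), the reduction at $\ell=3$ and $5$ is potentially good. Let $g$ be a Frobenius element at $\ell$, and put $t=\ell(\tr\alpha_g)^2/\deg\alpha_g\le4\ell$. Then $t$ is a square or $d$ times a square, and
$$\theta(g)+\theta(g)^{-1}+2\equiv t/\ell\pmod q.$$
Let $\beta,\bar\beta$ be the roots of $X^2-\sqrt t\,X+\ell$, and put $A=\beta^{12}+\bar\beta^{12}\in\Z$. Then $\theta(g)^6+\theta(g)^{-6}\equiv A/\ell^6$. By \eqref{eq:theta}, $q$ divides $1+\ell^{12}-A$ if $x\in\{0,1\}$, and it divides $\ell^4+\ell^8-A$ if $x\in\{\frac13,\frac23\}$.

These numbers are listed in Table \ref{t1}. The prime $\ell=3$ leaves $q\in\{19,37,97\}$ in the first case and $q\in\{11,17\}$ in the second. The prime $\ell=5$ removes $19$ and $97$.
\end{proof}

\subsection{The case of real $K$}

\begin{proposition}\label{real}
Suppose that $K$ is real and $j(E)$ is integral. Then $|\Nm h(P)|\ne q^e$ for every $q$-step $P$. If $d\ge23$, then $m$ is prime.
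\end{proposition}

\begin{proof}
Fix $K\subset\mathbb R$. Up to real scaling, a lattice stable under complex conjugation is $\Z+iY\Z$ (type $+$) or $\Z+\frac{1+iY}2\Z$ (type $-$), with $Y>0$. Put $u=\log Y$. A real isogeny of odd prime degree $r$ preserves the type and changes $u$ by $\pm\log r$. The sign records whether the kernel lies on the real or the imaginary axis. A real $2$-isogeny either joins two lattices of type $+$ and changes $u$ by $\pm\log2$, or changes the type and preserves $u$. Lattices of the same type with opposite $u$ are homothetic.

So the invariant $\Psi=-\log\bigl(|\Delta(\tau)|(\operatorname{Im}\tau)^6\bigr)$ defines two even functions $\Psi_\pm(u)$. Along a $q$-step $P$ it increases by $\frac{12}e\log|h(P)|-6\log q$. The sum of the increments along $P$ and along its $d$-isogenous image $P^\sigma$ is
\begin{equation}\label{eq:delta}
\delta=\tfrac{12}e\log|\Nm h(P)|-12\log q,\qquad|\delta|\le12\log q.
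\end{equation}
The bound holds because $h(P)$ divides $q^e$ in $\OO_K$.

First suppose that $q=2$ and the step changes the type. The product formula for $\Delta$ gives $\Psi_+(u)-\Psi_-(u)\ge\pi e^{|u|}-6\log2$. The two values of $u$ differ by $\log d$. So $|\delta|\ge2\pi\sqrt d-12\log2>12\log2$, contradicting \eqref{eq:delta}. Hence all steps preserve the type.

Put $\lambda=2\pi$ for type $+$ and $\lambda=\pi$ for type $-$. The odd function $\psi=\Psi_\pm'$ is given by
$$\psi(u)=\lambda Y-6+\varepsilon(Y),\qquad\varepsilon(Y)=-24\lambda Y\sum_{i\ge1}(\pm1)^i\sigma_1(i)\exp(-\lambda iY).$$
Estimating termwise, $|\varepsilon|\le3.8$ for $Y\ge1$, while $|\varepsilon|\le0.3$ and $|\varepsilon'|\le1$ for $Y\ge2$. Let
$$\Theta(u)=\psi(u+\tfrac12\log d)+\psi(u-\tfrac12\log d),\qquad Y_\pm=\sqrt d\,\exp(\pm u).$$
The function $\Theta$ is odd. We claim that for $u\ge0$
\begin{equation}\label{eq:Theta}
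\Theta(u)\ge(\lambda-1)(Y_+-Y_-)=2(\lambda-1)\sqrt d\,\sinh u.
\end{equation}
If $Y_-\ge2$, this follows from $|\varepsilon'|\le1$. If $1\le Y_-<2$, then $Y_+>9.5$, so $|\varepsilon(Y_+)-\varepsilon(Y_-)|\le4.1<Y_+-Y_-$. If $Y_-<1$, then $Y_+>19$ and $\Theta(u)\ge\lambda Y_+-13$. This proves the claim.

Put $L=\log q$. The four curves of $P$ and $P^\sigma$ have $u=u_0\pm\frac12L\pm\frac12\log d$ for some $u_0$, which we call the centre of the step. By \eqref{eq:Theta},
\begin{equation}\label{eq:low}
|\delta|=\Bigl|\int_{u_0-L/2}^{u_0+L/2}\Theta(u)\,du\Bigr|\ge4(\lambda-1)\sqrt d\,\sinh|u_0|\,\sinh(L/2).
\end{equation}
If $u_0=0$, then two of the curves are isomorphic and joined by a cyclic $dq$-isogeny, giving CM. So $\delta\ne0$, which is the first assertion.

Now let $d\ge23$, and suppose $qq'\mid m$ with primes $q\le q'$. There are two $q$-steps whose centres differ by $\log q'$, so one of them has $|u_0|\ge L/2$. Then \eqref{eq:delta} and \eqref{eq:low} give
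$$(\lambda-1)\sqrt{23}\,(q-1)^2/q\le12\log q.$$
For $q=2$ the type is $+$, and the two sides are $12.6\ldots$ and $8.3\ldots$\,. For $q=3$ the left side exceeds $13.6$ and the right side is less than $13.2$. For $q\ge5$ the left side exceeds $6q$. In every case we have a contradiction.
\end{proof}

\subsection{The case of imaginary $K$}

\begin{proposition}\label{half}
Suppose that $K$ is imaginary, $q\ge11$ and $q\ne13$. Then $x\ne1/2$.
\end{proposition}

\begin{proof}
Suppose $x=1/2$. By Lemma \ref{int}(c), $j(E)$ is integral. So $h(P)^2/q^e\in\OO_K^\times$ and $\Nm h(P)=q^e$. By Lemma \ref{pos}(a), the points $P$ and $P^\sigma$ lie in one annulus $A_s$. Let $z_1,z_2$ be their coordinates as in \eqref{eq:h}, and put $a=e/k_s$. Then $z_1z_2/\pi\in\Q_q$ is an $a$-th root of unity. Since $\gcd(e,q-1)\le2$, it equals $\pm1$. The value $+1$ means $P^\sigma=wP$, contrary to \eqref{eq:ne}.

So $z_1z_2=-\pi$ and $a$ is even. Then $e\in\{2,6\}$ and $k_s$ is odd. Hence $q$ ramifies in $K$, and $z_1\notin\Q_q$. Now $\OO_K^\times=\{\pm1\}$ and $-q^e$ is not a square in $K$, so $h(P)^2=q^e$. It follows that $z_1^2/\pi$ is an $a$-th root of unity in a ramified quadratic extension of $\Q_q$, and so $z_1^2=\pm\pi$. Therefore $z_2=-z_1$ and $z_1^2=\pi$. Thus $P=wP$, again contrary to \eqref{eq:ne}.
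\end{proof}

\begin{proposition}\label{imag}
Suppose that $K$ is imaginary, $j(E)$ is integral and $d\ge23$. Then $m$ is prime.
\end{proposition}

\begin{proof}
By Lemma \ref{char} and Proposition \ref{half}, every prime $q\mid m$ lies in $\EE$. Let $P$ be a $q$-step with $q\ne11$. Then $\zeta=h(P^\sigma)/h(P)$ is a root of unity, and $\Nm h(P)=q^k$ with $0\le k\le2e$. We have $k\ne e$. In genus zero this follows from \eqref{eq:ne}. For $q=17$ and $37$ it follows from Proposition \ref{half}, and then $|k-e|=1$ by Lemma \ref{char}.

We claim that $\zeta=1$. Suppose first that $d$ has a prime of residue degree one in $K$. A $d$-isogeny reduces there to Frobenius or its dual. So $P$ and $P^\sigma$ have the same reduction, and $\zeta=1$.

Suppose next that $d$ is inert. At the prime $d$, our point on $X_0(dq)$ has the same position as its conjugate, which is also its image under $w_d$. So this position is $1/2$. The point is defined over an unramified extension, so the node has even thickness. By \cite{DR}, the reduction of $P$ modulo $d$ then has an automorphism of order $4$. It is thus the reduction of an elliptic point $Q$ of order $2$ on $X_0(q)$, and $d\equiv3\pmod4$.

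If $q=2$, then $Q$ is rational, and again $\zeta=1$. Otherwise $q\in\{5,13,17,37\}$. The point $Q$ is defined over $\Q(i)$ and is conjugate to $w_qQ$. Taking norms gives $q^k\equiv q^e\pmod d$. As $d\ge23$, the only possibility is $q=5$, $d=31$ and $k\in\{0,6\}$. Reversing the step, we may assume $k=0$. Then $h(P)$ is a root of unity, and its trace lies in $[-2,2]$. But $h(Q)$ is a root of $X^2+22X+125$, so this trace is $-22$ modulo $31$. This contradiction proves the claim.

Thus $h(P)=h(P^\sigma)$. In genus zero this contradicts \eqref{eq:ne}. For $q=17$, both points lie in $A_0$, where $h$ is injective by \eqref{eq:h}, and we get the same contradiction. So the prime factors of $m$ lie in $\{11,37\}$.

Suppose that $m$ is composite. If $37\mid m$, there are two distinct $37$-steps $P,P'$, which we orient to have position $0$. Then $h(P),h(P')\in\{\pm1\}$. Here $h$ has degree $3$, so the fibre of $h$ through either point consists of a conjugate pair and a non-cuspidal rational point. The curve $X_0(37)$ has just two non-cuspidal rational points, and $w$ swaps them \cite{MS}. Since $h\cdot(h\circ w)=37$, at most one of them has $h=\pm1$. So $P'\in\{P,P^\sigma\}$, and this gives CM.

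If $37\nmid m$, then $121\mid m$. Now Lemma \ref{pos}(b) gives an $11$-step with $x\in\{0,1\}$, contradicting Lemma \ref{char}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{qcurve}]
Let $q\mid m$ be a prime outside $\EE$. Lemma \ref{char} gives $x=1/2$. By Lemma \ref{int}(c), $j(E)$ is integral, and so $|\Nm h(P)|=q^e$. This contradicts Proposition \ref{real} if $K$ is real, and Proposition \ref{half} if $K$ is imaginary. So every prime factor of $m$ lies in $\EE$.

Now let $d\ge23$ and let $m$ be composite. If $d=23$ and $4\mid m$, we obtain a non-CM quadratic point on $X_0(92)$, and there is none \cite{NV}. Otherwise $j(E)$ is integral by Lemma \ref{int}(b), and Proposition \ref{real} or \ref{imag} gives a contradiction.
\end{proof}

\section{Results}\label{sec:res}

\subsection{The prime levels $131<p<389$}

\begin{proof}[Proof of Theorem \ref{prime}]
Condition (A) holds, so $\Sigma=S\cap\F_p$ is good. Let $P$ be a non-CM quadratic point, with $x_1=x(P)$ and $x_2=x(P^\sigma)$. Applying $w$ and $\sigma$, we may assume $x_1+x_2\le1$ and $x_1\le x_2$.

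For $s\in\Sigma$ and $y\in A_s$, the element $c_s=\iota(wy)/w\iota(y)\in T$ lifts $[0-\infty]$. By \eqref{eq:val}, $v(\gamma(c_s))=\gamma_sk_s$ for all $\gamma\in\Lambda$. If $\gamma\in\Z[\Sigma]^0$ and $\gamma_s=0$, then $f_\gamma(y)$ reduces to $F_\gamma(s)$, and $\gamma(c_s)$ reduces to $F_\gamma(s)^2$. By Lemma \ref{pos}(a), one of the following two cases occurs.

\emph{Case 1: $P$ is balanced, or $(x_1,x_2)$ is $(0,0)$, $(0,\frac12)$ or $(\frac14,\frac14)$.}
Put $k=2-2(x_1+x_2)\in\{0,1,2\}$. The class of
$$(1-w)(P+P^\sigma)-k(\infty-0)$$
lies in $M$, by Lemma \ref{bal} in the balanced case and by comparing valuations in the others. It is torsion by (A), hence zero.

The curve $X_0(p)$ is neither hyperelliptic \cite{Og} nor trigonal \cite{HS}. So $k=0$ gives $P^\sigma=wP$, and $k=1$ is impossible. If $k=2$, then $X_0(p)$ is tetragonal, so $p\in\{167,191\}$ \cite{JP}. This is excluded by Lemma \ref{good} and Proposition \ref{local}(c).

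\emph{Case 2: $p\equiv2\pmod3$, and $(x_1,x_2)$ is $(0,\frac13)$, $(0,\frac23)$, $(\frac13,\frac13)$, $(\frac16,\frac16)$ or $(\frac13,\frac12)$.}
In the first four subcases, put $k=3(x_1+x_2)$. Then $\iota(P)^3\iota(P^\sigma)^3c_0^{-k}$ is bounded, so it represents an element of $M$. In the last subcase, use $\iota(P)^6\iota(P^\sigma)^6c_0^{-2}c_{1728}^{-3}$ instead.

Evaluate $\gamma=[s]-[s']$ on this element and reduce modulo $p$. Here $s,s'$ lie in $\Sigma\setminus\{0\}$, and in the last subcase they also differ from $1728$. Let $j_1$ be the reduction of $j(P)$. In the five subcases we find, in order, that
\begin{equation}\label{eq:five}
(j_1-s)^3s,\qquad(j_1-s)^3/s,\qquad s^2,\qquad s^4,\qquad s^2
\end{equation}
is independent of $s$. If $j_1=\infty$, the factor $(j_1-s)^3$ is omitted. This is impossible when $\#\Sigma\ge6$. By \eqref{eq:count} and \cite{Wa}, the only primes $p\equiv2\pmod3$ in our range with $\#\Sigma\le5$ are $137$, $197$ and $317$.

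For these three primes $1728$ is ordinary, so the last subcase does not occur. Table \ref{t2} gives three nonzero elements $s_i=a_i^3$ of $\Sigma$ with $s_1^4\ne s_2^4$. This excludes the third and fourth subcases, and also $j_1=\infty$. Cubing is bijective on $\F_p$. So in the first two subcases the vectors $(1)_i$, $(a_i^3)_i$ and $(a_i^{\mp1})_i$ would be linearly dependent. Up to nonzero factors, the two determinants are
$$\textstyle\sum_{i\le i'}a_ia_{i'}\qquad\text{and}\qquad\sum_ia_i.$$
Table \ref{t2} shows that neither vanishes. So Case 2 does not occur.
\end{proof}

\begin{proof}[Proof of Corollary \ref{list}]
For the listed primes, $X_0^+(p)$ has genus between $2$ and $6$. Its rational points were determined in \cite{BDMTV,AABCCKW}. The only non-CM points are those found by Galbraith \cite{Ga}, one each for $p=137$, $191$ and $311$. Their preimages are quadratic by \cite{Ma78}. Now apply Theorem \ref{prime}.
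\end{proof}

\subsection{The composite levels}

\begin{proof}[Proof of Theorem \ref{main}]
The curve $X_0(97)$ has no non-CM quadratic points \cite{AKMNOV}, so we may assume $p\ne97$. The hypothesis of Corollary \ref{down} then holds, by Theorem \ref{prime} for $p=163,193$ and by Lemma \ref{good} otherwise.

Let $P$ be a non-CM quadratic point on $X_0(pm)$, with $m>1$. Then $p\nmid m$, and either $P^\sigma=w_pP$, or $m$ is prime and $P^\sigma=w_mP$. This proves (b).

In the first case, Theorem \ref{qcurve} with $d=p$ gives $m\in\EE$. In the second case, suppose $m\notin\EE$. Then $m\ge19$, and Theorem \ref{qcurve} with $d=m$ gives $p\in\EE$, which is false. This proves (a).
\end{proof}

\subsection{The CM points}
A quadratic CM point has a $j$-invariant of degree at most $2$, so it comes from one of the $42$ orders of class number at most $2$. The residue fields of the points of $X_0(N)$ above each order are given for every $N$ in \cite{CS}. Together with Theorem \ref{main}(a) and Corollary \ref{list}, this gives the complete list of non-cuspidal quadratic points at the levels concerned. For a prime $p>131$, there is one conjugate pair of quadratic CM points for each order of class number one in which $p$ splits, defined over the CM field, and there are no others.

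\section{Tables}\label{sec:tab}

Table \ref{t1} contains the numbers used in Lemma \ref{char}. For $d\ge19$, the only non-square value of $t$ is $t=19$, which requires $d=19$ and $\ell=5$. In Table \ref{t2}, $s_1$ and $s_2$ are the reductions of $54000$ and $-12288000$. The invariant $s_3$ is the reduction of $-960^3$ for $p=137$, and of $8000$ for $p=197$ and $317$.

\begin{table}[ht]
\caption{Frobenius elements at $3$ and $5$}\label{t1}
\begin{tabular}{ccrll}
\toprule
$\ell$&$t$&$A$&$1+\ell^{12}-A$&$\ell^4+\ell^8-A$\\
\midrule
$3$&$0,9$&$1458$&$2^6\cdot7^2\cdot13^2$&$2^6\cdot3^4$\\
$3$&$1$&$-1358$&$2^6\cdot3^2\cdot5^2\cdot37$&$2^6\cdot5^3$\\
$3$&$4$&$658$&$2^5\cdot3^2\cdot19\cdot97$&$2^5\cdot11\cdot17$\\
\midrule
$5$&$0$&$31250$&$17\bmod19,\quad49\bmod97$&\\
$5$&$1,19$&$-28334$&$17\bmod19,\quad75\bmod97$&\\
$5$&$4,16$&$23506$&$9\bmod19,\quad33\bmod97$&\\
$5$&$9$&$-25774$&$3\bmod19,\quad37\bmod97$&\\
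\bottomrule
\end{tabular}
\end{table}

\begin{table}[ht]
\caption{Supersingular invariants $s_i=a_i^3$ in $\F_p$}\label{t2}
\begin{tabular}{cccccc}
\toprule
$p$&$s_1,s_2,s_3$&$a_1,a_2,a_3$&$s_1^2,s_2^2$&$\sum a_i$&$\sum_{i\le i'}a_ia_{i'}$\\
\midrule
$137$&$22,78,136$&$63,18,-1$&$73,56$&$80$&$4$\\
$197$&$22,72,120$&$39,-5,20$&$90,62$&$54$&$67$\\
$317$&$110,188,75$&$-95,-117,20$&$54,157$&$125$&$191$\\
\bottomrule
\end{tabular}
\end{table}

\begin{thebibliography}{99}
\bibitem{AABCCKW} N. Ad\v zaga, V. Arul, L. Beneish, M. Chen, S. Chidambaram, T. Keller and B. Wen, \emph{Quadratic Chabauty for Atkin--Lehner quotients of modular curves of prime level and genus 4, 5, 6}, Acta Arith. 208 (2023).
\bibitem{AKMNOV} N. Ad\v zaga, T. Keller, P. Michaud-Jacobs, F. Najman, E. \"Ozman and B. Vukorepa, \emph{Computing quadratic points on modular curves $X_0(N)$}, Math. Comp. 93 (2024).
\bibitem{BDMTV} J. Balakrishnan, N. Dogra, J. S. M\"uller, J. Tuitman and J. Vonk, \emph{Quadratic Chabauty for modular curves: algorithms and examples}, Compos. Math. 159 (2023).
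\bibitem{BNP} B. Banwait, F. Najman and O. Padurariu, \emph{Cyclic isogenies of elliptic curves over fixed quadratic fields}, Math. Comp. 93 (2024).
\bibitem{BP} Yu. Bilu and P. Parent, \emph{Serre's uniformity problem in the split Cartan case}, Ann. of Math. 173 (2011).
\bibitem{Box} J. Box, \emph{Quadratic points on modular curves with infinite Mordell--Weil group}, Math. Comp. 90 (2021).
\bibitem{BN} P. Bruin and F. Najman, \emph{Hyperelliptic modular curves $X_0(n)$ and isogenies of elliptic curves over quadratic fields}, LMS J. Comput. Math. 18 (2015).
\bibitem{Br} A. Brumer, \emph{The rank of $J_0(N)$}, Ast\'erisque 228 (1995).
\bibitem{Ca} H. Carayol, \emph{Formes modulaires et repr\'esentations galoisiennes \`a valeurs dans un anneau local complet}, Contemp. Math. 165 (1994).
\bibitem{CS} P. L. Clark, \emph{CM elliptic curves: volcanoes, reality and applications}, Part I; Part II with F. Saia (2022).
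\bibitem{DR} P. Deligne and M. Rapoport, \emph{Les sch\'emas de modules de courbes elliptiques}, Lecture Notes in Math. 349 (1973).
\bibitem{El} J. Ellenberg, \emph{Galois representations attached to $\Q$-curves and the generalized Fermat equation $A^4+B^2=C^p$}, Amer. J. Math. 126 (2004).
\bibitem{Em} M. Emerton, \emph{Optimal quotients of modular Jacobians}, Math. Ann. 327 (2003).
\bibitem{Ga} S. Galbraith, \emph{Rational points on $X_0^+(p)$}, Experiment. Math. 8 (1999).
\bibitem{Gr} B. Gross, \emph{Heights and the special values of $L$-series}, CMS Conf. Proc. 7 (1987).
\bibitem{HS} Y. Hasegawa and M. Shimura, \emph{Trigonal modular curves}, Acta Arith. 88 (1999).
\bibitem{JP} D. Jeon and E. Park, \emph{Tetragonal modular curves}, Acta Arith. 120 (2005).
\bibitem{Ka} N. Katz, \emph{$p$-adic properties of modular schemes and modular forms}, Lecture Notes in Math. 350 (1973).
\bibitem{Ke} M. Kenku, \emph{On the modular curves $X_0(125)$, $X_1(25)$ and $X_1(49)$}, J. London Math. Soc. 23 (1981).
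\bibitem{KL} V. Kolyvagin and D. Logachev, \emph{Finiteness of the Shafarevich--Tate group and the group of rational points for some modular abelian varieties}, Leningrad Math. J. 1 (1990).
\bibitem{LF} S. Le Fourn, \emph{Surjectivity of Galois representations associated with quadratic $\Q$-curves}, Math. Ann. 365 (2016).
\bibitem{MD} Yu. Manin and V. Drinfeld, \emph{Periods of $p$-adic Schottky groups}, J. Reine Angew. Math. 262/263 (1973).
\bibitem{Ma77} B. Mazur, \emph{Modular curves and the Eisenstein ideal}, Publ. Math. IH\'ES 47 (1977).
\bibitem{Ma78} B. Mazur, \emph{Rational isogenies of prime degree}, Invent. Math. 44 (1978).
\bibitem{MS} B. Mazur and P. Swinnerton-Dyer, \emph{Arithmetic of Weil curves}, Invent. Math. 25 (1974).
\bibitem{Mo} F. Momose, \emph{Rational points on the modular curves $X_0^+(N)$}, J. Math. Soc. Japan 39 (1987).
\bibitem{NN} F. Najman and I. Novak, \emph{Quadratic points on modular curves $X_0(N)$ for $N\le100$}, Res. Number Theory 12 (2026); corrected version arXiv:2508.14480.
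\bibitem{NV} F. Najman and B. Vukorepa, \emph{Quadratic points on bielliptic modular curves}, Math. Comp. 92 (2023).
\bibitem{Og} A. Ogg, \emph{Hyperelliptic modular curves}, Bull. Soc. Math. France 102 (1974).
\bibitem{OS} E. \"Ozman and S. Siksek, \emph{Quadratic points on modular curves}, Math. Comp. 88 (2019).
\bibitem{Pa} P. Parent, \emph{Towards the triviality of $X_0^+(p^r)(\Q)$ for $r>1$}, Compos. Math. 141 (2005).
\bibitem{Re} M. Rebolledo, \emph{Module supersingulier, formule de Gross--Kudla et points rationnels de courbes modulaires}, Pacific J. Math. 234 (2008).
\bibitem{Ri} K. Ribet, \emph{On modular representations of $\mathrm{Gal}(\overline\Q/\Q)$ arising from modular forms}, Invent. Math. 100 (1990).
\bibitem{Ta} J. Tate, \emph{The non-existence of certain Galois extensions of $\Q$ unramified outside $2$}, Contemp. Math. 174 (1994).
\bibitem{Tu} G. \c Turca\c s, \emph{On Serre's uniformity question and the Bombieri--Lang conjecture}, arXiv:2612.13015.
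\bibitem{Wa} M. Watkins, \emph{Class numbers of imaginary quadratic fields}, Math. Comp. 73 (2004).
\bibitem{Yap} J. W. Yap, \emph{A new proof of Merel's uniform boundedness theorem}, arXiv:2611.39721.
\end{thebibliography}

\end{document}
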